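\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\VV}{\mathbb V}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cZ}{\mathcal Z}\newcommand{\fA}{\mathfrak A}
\newcommand{\bE}{\mathbf E}\newcommand{\bF}{\mathbf F}
\newcommand{\pt}{\mathsf p}\newcommand{\lin}{\mathsf l}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
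\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Superrigidity for embeddings of lattice factors]{Non-commutative Margulis superrigidity for embeddings of lattices in $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\Gamma$ be a lattice and $\Lambda$ a discrete subgroup of $\SL_3(\R)$. We prove that every embedding of $L(\Gamma)$ into an amplification of $L(\Lambda)$ has finite index and forces $\Lambda$ to be a lattice. Combined with the recent classification of finite index correspondences, this shows that all such embeddings are built from group embeddings and finite dimensional representations. In particular, every unital endomorphism of $L(\SL_3(\Z))$ is an automorphism.
\end{abstract}
\maketitle

\section{Introduction}
Margulis' superrigidity theorem \cite{Ma91} describes the homomorphisms from a higher rank lattice to a Lie group, without asking that the image be a lattice. The corresponding problem in operator algebras is to describe all embeddings between the group von Neumann algebras of such lattices.

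Boundary theory has brought this circle of questions within reach. By the non-commutative factor theorem of Boutonnet--Houdayer \cite{BH23}, the inclusion $L(\Gamma)\subset L^\infty(G/P)\rtimes\Gamma$ remembers the rank of $G$. Amrutam--Jiang--Zhou \cite{AJZ26} extended that theorem to tracial coefficients, and Houdayer--Ioana \cite{HI25} recovered the Weyl group from a larger inclusion. In these results the boundary is part of the data. Very recently, OpenAI \cite{OAI26} classified the \emph{finite index} correspondences between the factor of a property (T) lattice in characteristic zero and any other group factor. This settles Connes' rigidity conjecture for such lattices, and is the analogue of Mostow rigidity. It leaves open the analogue of Margulis' theorem, since an embedding might have infinite index. Approximation properties rule out some embeddings between lattice factors \cite{CH89}, but they cannot separate two lattices in the same group. Embeddings have been completely classified for specially constructed factors, see \cite{PV22}. We solve the problem for lattices in $\SL_3(\R)$.

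Let $A<\Gamma$ have finite index, let $\iota:A\to\Lambda$ be an injective homomorphism and let $\varrho:A\to\mathrm U(d)$ be a representation. Inducing $g\mapsto\varrho(g)\otimes u_{\iota(g)}$ from $A$ to $\Gamma$ gives a unital embedding $L(\Gamma)\to M_{d[\Gamma:A]}(\C)\otimes L(\Lambda)$. We call these embeddings \textbf{standard}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a lattice and $\Lambda$ a discrete subgroup of $G=\SL_3(\R)$. Let $p\in M_k(\C)\otimes L(\Lambda)$ be a nonzero projection and
\[
\theta:L(\Gamma)\to p\,(M_k(\C)\otimes L(\Lambda))\,p
\]
a unital normal $*$-homomorphism. Then $\Lambda$ is a lattice, the image of $\theta$ has finite index, and $\theta$ is unitarily equivalent to a finite direct sum of standard embeddings. In particular, $(\Tr\otimes\tau_\Lambda)(p)$ is an integer, and $\Gamma$ and $\Lambda$ are abstractly commensurable.
\end{thm}

With character rigidity, this takes the familiar form of a superrigidity theorem.

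\begin{cor}\label{cor:main}
Let $\Gamma,\Lambda$ be as above, and let $\pi:\Gamma\to\mathcal U(L(\Lambda))$ be any homomorphism. Then either $\pi$ is a direct sum of finite dimensional representations, or
\[
\pi(g)=\chi(g)\,u\,u_{\iota(g)}u^*\qquad(g\in\Gamma)
\]
for a character $\chi:\Gamma\to\mathbb T$, a unitary $u\in L(\Lambda)$ and an injective homomorphism $\iota:\Gamma\to\Lambda$. Moreover, every unital endomorphism of $L(\Gamma)$ is an automorphism.
\end{cor}

The proof has four steps. As in the work of Margulis and Zimmer \cite{Ma91,Zi84}, we induce $\theta$ to $G$ and follow a singular one-parameter subgroup, whose centralizer is non-amenable.

First, we build a boundary map. It attaches to each point of the projective plane a projection valued measure on the projective plane (Proposition~\ref{prop:boundary}). We use Ozawa's solidity argument \cite{Oz04}, boundary pieces in the spirit of \cite{BIP21}, and the unique factorization that underlies the Haagerup inequality of \cite{RRS98}.

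Second, we lift these measures from the projective plane to $\R^3/\{\pm1\}$ (Proposition~\ref{prop:heights}). For this, the matrix norm has to be concentrated on the Fourier support of the induced cocycle. A spectral gap argument in the style of Popa \cite{Po08} does not apply directly, because the relevant Fourier multipliers are not known to be bounded on $L(\Lambda)$. Proposition~\ref{prop:link} removes this obstacle and is the main new tool.

Third, the lifts are homogeneous of some degree $c$, which is the factor by which $\theta$ stretches distances. We show that the boundary map is $c$-H\"older along lines on a dense set of vectors. Since it is not constant, $c\le1$ (Proposition~\ref{prop:speed}).

Finally, an embedding that does not stretch must fill a positive proportion of large balls. This gives the following theorem.

\begin{thm}\label{thm:index}
In the setting of Theorem~\ref{thm:main}, $\Lambda$ is a lattice and the relative commutant of $\theta(L(\Gamma))$ is atomic. For each of its minimal projections $q$, the inclusion $\theta(L(\Gamma))q\subset q(M_k(\C)\otimes L(\Lambda))q$ has finite index.
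\end{thm}

The proof of Theorem~\ref{thm:index} uses no result of the preprint \cite{OAI26}, whose main theorem enters only in the passage to Theorem~\ref{thm:main}. We do owe part of our plan to the outline in its introduction: projection valued boundary measurements, an isometric link between two copies of the module, heights, and a bound on the speed followed by a volume count. The correspondences treated there are finite on both sides, while ours are finite on one side only. Our argument uses the geometry of $\SL_3(\R)$, and we do not prove the analogous statement for other ambient groups.

\subsection*{Conventions}
POVM and PVM stand for positive operator valued measure and projection valued measure. A POVM need not have total mass $1$, and we regard it as a map on bounded Borel functions. We fix a free ultrafilter on $\mathbb N$, and \emph{all limits in $n$ are taken along it}. The letter $C$ denotes constants that may change from line to line. We use the Howe--Moore theorem \cite{HM79} freely: matrix coefficients of a unitary representation of $G$ without invariant vectors vanish at infinity.

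\section{Proof of the main results}
\subsection{Measurements}
Put $M_0=M_k(\C)\otimes L(\Lambda)$, scale its canonical trace so that $\tau(p)=1$, and let $\cC=\theta(L(\Gamma))'\cap pM_0p$. The elements $\theta(\gamma):=\theta(u_\gamma)$ are orthonormal. Normalize Haar measure so that $X=G/\Gamma$ has volume one, and set
\[
M=L^\infty(X)\ol\otimes M_0,\qquad N=L^\infty(X)\otimes M_k(\C).
\]
Each $\xi\in L^2(M)$ has a Fourier series $\sum_{s\in\Lambda}\xi_su_s$ with $\xi_s\in L^2(N)$. For $f\in\ell^\infty(\Lambda)$ let $m_f(\xi)=\sum f(s)\xi_su_s$. Let $\fA\subset M$ be the norm closure of the finitely supported elements. If $y\in M$ is finitely supported, then
\begin{equation}\label{eq:comm}
m_f(\xi y)-m_f(\xi)y=\sum_t m_{f(\cdot\,t)-f}(\xi)\,y_tu_t .
\end{equation}

Let $\alpha$ be the action of $G$ on $M$ by translation in $X$. It commutes with every $m_f$. Choose a Borel section $\varsigma:X\to G$ and put
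\[
w_g(\omega)=\theta\big(\varsigma(\omega)^{-1}g\,\varsigma(g^{-1}\omega)\big)\qquad(g\in G,\ \omega\in X).
\]
Then $g\mapsto w_g\in\mathcal U(pMp)$ is $\|\cdot\|_2$-continuous and $w_{gh}=w_g\alpha_g(w_h)$. The trace preserving action $\sigma_g=\mathrm{Ad}(w_g)\alpha_g$ on $pMp$ has fixed algebra $\cC$. Unfolding and Bessel's inequality give
\begin{equation}\label{eq:unfold}
\int_G\|(w_g)_s\|_2^2\,dg=\sum_{\gamma\in\Gamma}\|\theta(\gamma)_s\|_2^2<\infty\qquad(s\in\Lambda).
\end{equation}
The integrand is uniformly continuous, so it vanishes at infinity.

Let $\cK=L^2(M)p$, with the left action of $M$ and the unitary representation $R_g\xi=\alpha_g(\xi)w_g^*$ of $G$. We view elements of $Mp$ as vectors of $\cK$. Let $\cM\subset B(\cK)$ be the commutant of $N$. The group $G$ acts on $\cM$ by $g\cdot T=R_gTR_g^*$. On right multiplications by $pMp$ this action is $\sigma$. Hence Howe--Moore gives:
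\begin{itemize}
\item[(E)] An element of $\cM$ that commutes with all $u_s$ and is fixed by an unbounded subgroup of $G$ is right multiplication by an element of $\cC$.
\end{itemize}
A map $\Psi$ from functions on a $\Lambda$-space to $\cM$ is \textbf{covariant} if $u_s^*\Psi(f)u_s=\Psi(f\circ s)$ for all $s\in\Lambda$.

\begin{definition}
A \textbf{measurement} is a covariant unital positive map $\Phi:\ell^\infty(\Lambda)\to\cM$. Let $H<G$. A set $\mathcal T$ of measurements is \textbf{$H$-tame} if for all $g\in H$ and $\eps>0$ there are a finite set $D\subset\Lambda$ and $\eps'>0$ such that
\[
|\langle(g\cdot\Phi(f)-\Phi(f))y,y'\rangle|\le\eps
\]
for all $\Phi\in\mathcal T$, all contractions $y,y'\in Mp$, and all $f$ with $\|f\|_\infty\le1$ and $\max_{t\in D}\|f(\cdot\,t)-f\|_\infty\le\eps'$.
\end{definition}

The measurements form a compact set for pointwise weak convergence, and the closure of a tame set is tame. The main examples are
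\[
\Phi_g(f)\xi=m_f(\xi w_g)w_g^*,\qquad\text{which satisfy}\quad h\cdot\Phi_g=\Phi_{hg}.
\]

Put $a=\diag(4,\frac12,\frac12)$, $b=a^{-1}$ and $\ell=\R e_2\oplus\R e_3$. Let $Q$ and $Q^-$ be the stabilizers of $\R e_1$ and $\ell$. They are maximal subgroups of $G$, and we denote their unipotent radicals by $Q_u$ and $Q_u^-$. Let $\Delta=\SL_2(\Z)$, acting on $\ell$ and fixing $e_1$. It commutes with $a$.

\begin{lemma}\label{lem:tame}
The measurement $\Phi_1$ is $G$-tame. The set $\{\Phi_{a^n}\}_{n\ge0}$ is $Q$-tame and the set $\{\Phi_{b^n}\}_{n\ge0}$ is $Q^-$-tame.
\end{lemma}
\begin{proof}
Put $\xi=yw_h$, $\xi'=y'w_h$ and $v=\alpha_h(w_g)$. Then $\langle\Phi_{hg}(f)y,y'\rangle=\langle m_f(\xi v),\xi'v\rangle$. For $g$ in a compact set, $w_g$ is $\eps$-close in $\|\cdot\|_2$ to one of finitely many finitely supported contractions. Replace $w_g$ by such a contraction and apply \eqref{eq:comm}. If $f$ is sufficiently invariant, the expression is within $5\eps$ of $\langle m_f(\xi),\xi'\rangle=\langle\Phi_h(f)y,y'\rangle$, uniformly in $h\in G$. It remains to note that $ga^n=a^n(a^{-n}ga^n)$, and that $a^{-n}ga^n$ is bounded for $g\in Q$. The same applies to $b$.
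\end{proof}

Let $\cZ$ be the group of unitaries of $\cK$ generated by $R_a$ and the right multiplications by $\mathcal U(\cC)$. It acts on measurements by conjugation. For $z\in\cZ$, the element $v=(zp)^*$ is a unitary of $pMp$, and
\[
(z\cdot\Phi_1)(f)\xi=m_f(\xi v)v^* .
\]
The group $\cZ$ commutes with $R_\Delta$ and preserves the unit ball of $Mp$. So the $\cZ$-orbit of a $\Delta$-tame measurement is a $\Delta$-tame set. We call a measurement \textbf{basic} if it lies in the closure of $\cZ\cdot\Phi_1$.

\subsection{The boundary map}
Let $\PP$ and $\PP^*$ be the spaces of points and of lines of the real projective plane, and let $\mathcal F$ be the space of flags. For $s\in G$ with singular values $\mu_1\ge\mu_2\ge\mu_3$, put
\[
\delta_1(s)=\log(\mu_1/\mu_2),\qquad\delta_2(s)=\log(\mu_2/\mu_3),\qquad\delta=\min(\delta_1,\delta_2).
\]
Choose a singular value decomposition $s=k\,\diag(\mu_i)\,k'$, and let $\pt(s)=k[e_1]\in\PP$ and $\lin(s)=k[e_1,e_2]\in\PP^*$. For fixed $t,t'\in G$, the differences $\delta_i(tst')-\delta_i(s)$ are bounded, and the distance from $\pt(tst')$ to $t\,\pt(s)$ tends to $0$ as $\delta_1(s)\to\infty$. The same holds for $\lin$ and $\delta_2$. Also $\delta_1(s^{-1})=\delta_2(s)$.

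The \textbf{point part} of a measurement $\Phi$ is the POVM on $\PP$ given by
\[
E^\Phi(f)=\lim_{r\to\infty}\Phi\big(f(\pt)1_{\{\delta_1>r\}}\big)\qquad(f\in C(\PP)).
\]
The limit is monotone for $f\ge0$. It does not change if the indicator is replaced by a function of $\delta_1$ that rises linearly from $0$ to $1$ on $[r,2r]$. With that choice, the function inside is almost invariant under any given right translation, and almost covariant under any given left translation. Thus $E^\Phi$ is covariant, and it is fixed by $H$ if $\Phi$ is $H$-tame. The \textbf{line part} $F^\Phi$ and the \textbf{flag part} are defined in the same way from $(\lin,\delta_2)$ and $((\pt,\lin),\delta)$.

\begin{lemma}\label{lem:solid}
\begin{itemize}
\item[(i)] A covariant POVM on $\mathcal F$ that is fixed by $\Delta$ is zero.
\item[(ii)] If $\mathcal T$ is $\Delta$-tame, then $\sup_{\Phi\in\mathcal T}\langle\Phi(1_{\{\delta>r\}})p,p\rangle\to0$ as $r\to\infty$.
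\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\Psi\ne0$ be such a POVM. By (E), $\Psi(1)$ is right multiplication by an element of $\cC$. After cutting $p$ by its support and conjugating by $\Psi(1)^{-1/2}$, we may assume $\Psi(1)=1$. Let $\mathcal R$ be the von Neumann algebra generated by $L^\infty(X)$ and $R_\Delta$. It commutes with $M_0$ and with $\Psi$.

Since $\Lambda$ is discrete, it acts amenably on $\mathcal F$. So the full crossed product $C(\mathcal F)\rtimes\Lambda$ is nuclear and contains $C_r^*(\Lambda)$. By covariance, $\Psi$ extends to a ucp map $M_k(\C)\otimes(C(\mathcal F)\rtimes\Lambda)\to\mathcal R'$. Hence the multiplication map $M_0\odot\mathcal R\to B(\cK)$ is min-continuous on $(M_k(\C)\otimes C_r^*(\Lambda))\odot\mathcal R$. A binormal ucp map on the algebraic tensor product of two von Neumann algebras is min-continuous as soon as it is so on a product of weakly dense $C^*$-subalgebras, one of which is locally reflexive \cite[Lemma 9.2.9]{BO08}. As $C_r^*(\Lambda)$ is exact, multiplication is min-continuous on $M_0\odot\mathcal R$.

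Write $w_g=\sum_\gamma1_{X(g,\gamma)}\theta(\gamma)$. For finite sets $D\subset\Delta$ and $B\subset\Gamma$, put
\[
T=\sum_{g\in D}\sum_{\gamma\in B}\theta(\gamma)\otimes1_{X(g,\gamma)}R_g .
\]
Its minimal norm can be computed on $\ell^2(\Gamma)\otimes\cK$. The bijection $(\omega,\gamma)\mapsto\varsigma(\omega)\gamma$ identifies this space with $L^2(G;L^2(M_0)p)$. There the $g$-th summand is translation by $g$ followed by a pointwise contraction. So $\|T\|\le\|\sum_{g\in D}\lambda_\Delta(g)\|$. On the other hand $w_gR_gp=p$. Letting $B$ exhaust $\Gamma$, we get $|D|\le\|\sum_{g\in D}\lambda_\Delta(g)\|$ for every $D$. This contradicts the non-amenability of $\Delta$.

(ii) Otherwise some limit point of $\mathcal T$ has a nonzero flag part, contradicting (i).
\end{proof}

For a closed set $O\subset\PP$ and $r>0$, let $T(O,r)=\{s\in\Lambda:\pt(s)\in O,\ \delta_2(s)\le r\}$. Every measurement has a Stinespring dilation $\Phi=J^*\pi(\cdot)J$ on a space where $N$ and $\Lambda$ act, with $J$ intertwining these actions, and with $\pi$ covariant and commuting with $N$.

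\begin{lemma}\label{lem:transverse}
Let $O,O'\subset\PP$ be closed and disjoint, and let $r>0$. There is $C$ with the following property. Let $y\in M$ be a contraction, and let $f,f'$ be bounded by $1$ and supported in $T(O,r)$ and $T(O',r)$, with $f$ finitely supported. Then, in the dilation of any measurement,
\[
\|m_f(y)^*\pi(f')\|\le C .
\]
If $\delta_1>R$ on both supports, the range of this operator lies in that of $\pi(1_{\{\delta>R-C\}})$.
\end{lemma}
\begin{proof}
Let $d_i(t)\in G$ be the diagonal matrix with entry $e^{2t/3}$ in position $i$ and $e^{-t/3}$ elsewhere. Take $s\in T(O,r)$ and $s'\in T(O',r)$, and put $t=\delta_1(s)$, $t'=\delta_1(s')$. Choose $h$ in a fixed compact subset of $G$ with $h[e_1]=\pt(s)$ and $h[e_2]=\pt(s')$. The map $g\mapsto d_i(-t)gd_i(t)$, $t\ge0$, keeps bounded subsets of the stabilizer of $[e_i]$ bounded. So $s\in hd_1(t)B$ and $s'\in hd_2(t')B$ for a fixed compact set $B$. Since $d_1(-t)d_2(t')$ is proportional to $\diag(e^{-t},e^{t'},1)$,
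\begin{equation}\label{eq:gaps}
\delta_1(s^{-1}s')=t'+O(1),\qquad\delta_2(s^{-1}s')=t+O(1).
\end{equation}

Suppose that $s^{-1}s'=s_1^{-1}s_1'$ for another such pair, with associated element $h_1$. By \eqref{eq:gaps}, both pairs have the same $t,t'$ up to $O(1)$. Put $g=h_1^{-1}s_1s^{-1}h=h_1^{-1}s_1's'^{-1}h$. Both $d_1(-t)gd_1(t)$ and $d_2(-t')gd_2(t')$ are bounded. The first bounds all entries of $g$ except $g_{12},g_{13}$, and the second bounds all except $g_{21},g_{23}$. So $s_1s^{-1}$ lies in a fixed finite subset of $\Lambda$.

Therefore the sets $s^{-1}T(O',r)$, $s\in T(O,r)$, have bounded overlap. The operator $u_s^*y_s^*\pi(f')$ has range in that of $\pi(1_{s^{-1}T(O',r)})$, and $\sum_sy_sy_s^*\le1$. This gives the norm bound. The last assertion follows from \eqref{eq:gaps}.
\end{proof}

The next two lemmas hold equally for line parts, as one sees by applying $s\mapsto(s^{T})^{-1}$ to $\Lambda$.

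\begin{lemma}\label{lem:unique}
If $\Phi$ is basic and $\Phi'$ is $\Delta$-tame, then $E^\Phi(O)E^{\Phi'}(O')=0$ for all disjoint Borel sets $O,O'\subset\PP$.
\end{lemma}
\begin{proof}
By regularity it is enough to treat continuous $f,f':\PP\to[0,1]$ with disjoint supports. Put $f_{R,r}=f(\pt)1_{\{\delta_1>R,\ \delta_2\le r\}}$. Since $\Phi$ has no flag part, $E^\Phi(f)=\lim_r\lim_R\Phi(f_{R,r})$ strongly. The same holds for $\Phi'$ and $f'$.

Fix $r$ and contractions $y,y'\in Mp$. Let $z\in\cZ$ and $v=(zp)^*$, and let $h$ be the restriction of $f_{R,r}$ to a finite set. In the dilation of $\Phi'$, Lemma~\ref{lem:transverse} gives
\begin{align*}
|\langle\Phi'(f'_{R,r})y',m_h(yv)v^*\rangle|
&=|\langle m_h(yv)^*\pi(f'_{R,r})Jy',Jv^*\rangle|\\
&\le C\langle\Phi'(1_{\{\delta>R-C\}})zp,zp\rangle^{1/2}.
\end{align*}
By Lemma~\ref{lem:solid}(ii) for the set $\cZ\cdot\Phi'$, the right side is at most some $\eps(R)\to0$ that does not depend on $z$. Let $h$ increase to $f_{R,r}$, and then let $z\cdot\Phi_1$ tend to $\Phi$. We get $|\langle\Phi'(f'_{R,r})y',\Phi(f_{R,r})y\rangle|\le\eps(R)$, and the lemma follows.
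\end{proof}

\begin{lemma}\label{lem:noinv}
If $\Phi$ is basic and $E^\Phi$ is fixed by $G$, then $E^\Phi=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:unique}, $E^\Phi=E^\Phi(1)E$ for a PVM $E$ on the support of $E^\Phi(1)$. This PVM is covariant and fixed by $G$.

The map $s\mapsto[(ss^T)^{-1}]$ sends $\Lambda$ equivariantly into the compact space of positive semidefinite forms modulo scalars. It turns $\Phi$ into a covariant POVM on that space. Let $v$ be its restriction to the set $Y$ of forms of rank two. Taking kernels makes $Y$ a bundle of hyperbolic planes over $\PP$, on which $G$ acts by fibrewise isometries. The image of $v$ on $\PP$ is $E^\Phi$, because $\Phi$ has no flag part. By Lemma~\ref{lem:solid}(ii), the POVMs $a^j\cdot v$ are tight on the vector $p$, and then on every vector by covariance. So a limit point $v_0$ of their Ces\`aro averages is a covariant POVM on $Y$ that is fixed by $a$ and has image $E^\Phi$. All the $g\cdot v_0$ have this image, hence commute with $E$.

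Choose a fibrewise isometric Borel trivialization $Y\cong\PP\times\mathbb H^2$ and a function $\phi\in C_c[0,\infty)$ with $\phi\ge0$. For $z\in\mathbb H^2$ put $\phi_z(x,y)=\phi(d(y,z))$. For $v',v''\in G\cdot v_0$, let
\[
B(v',v'')=\int_{\mathbb H^2}v'(\phi_z)\,v''(\phi_z)\,dz\in\cM .
\]
The integral converges weakly because $v'(\phi_z)^2\le\|\phi\|_\infty v'(\phi_z)$. Disintegrating over $E$, we see that it does not depend on the trivialization. Hence it commutes with $\Lambda$, and is right multiplication by an element of $pMp$. The trace of this element is a continuous $G$-invariant positive definite kernel on $G\cdot v_0$. In the associated unitary representation, $v_0$ is fixed by $a$, hence by $G$. As $\tau$ is faithful, $g\cdot v_0(\phi_z)=v_0(\phi_z)$ for all $g$ and $z$. Since $\phi$ is arbitrary and $E$ is fixed, $v_0$ is fixed by $G$.

A point of $Y$ determines, equivariantly, a rotation invariant probability measure on the flags through its kernel. So $v_0$ yields a covariant POVM on $\mathcal F$ of total mass $E^\Phi(1)$ that is fixed by $G$. Lemma~\ref{lem:solid}(i) finishes the proof.
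\end{proof}

Put $\Phi^+=\lim_n\Phi_{a^n}$ and $\Phi^-=\lim_n\Phi_{b^n}$. Both are basic.

\begin{proposition}\label{prop:boundary}
The algebra $\cC$ is atomic. If $\cC=\C p$, then after possibly replacing $\Lambda$ by its image under $s\mapsto(s^T)^{-1}$, both $E=E^{\Phi^+}$ and $F=F^{\Phi^-}$ are PVMs of total mass $1$. Their stabilizers in $G$ are $Q$ and $Q^-$.
\end{proposition}
\begin{proof}
If $\cC$ is not atomic, we may cut $p$ so that $\cC$ is diffuse. Choose unitaries $c_n\in\cC$ tending weakly to $0$. Then $\Phi(f)\xi=\lim_nm_f(\xi c_n)c_n^*$ defines a basic $G$-tame measurement that vanishes on finitely supported functions. The sets $\{\delta_1\le r,\delta_2\le r\}\cap\Lambda$ are finite, so $E^\Phi(1)+F^\Phi(1)\ge1$. This contradicts Lemma~\ref{lem:noinv}.

Now let $\cC=\C p$. By \eqref{eq:unfold}, $\Phi^\pm$ vanish on finitely supported functions. They have no flag part, so by (E) their point and line parts have scalar masses with sum $1$. Since $w_{b^n}=\alpha_{b^n}(w_{a^n})^*$, the mass $m$ of $E^{\Phi^+}$ equals that of $F^{\Phi^-}$. If $0<m<1$, Lemma~\ref{lem:unique} shows that $E^{\Phi^+}$ and $E^{\Phi^-}$ are nonzero multiples of one PVM. It is fixed by $Q$ and by $Q^-$, hence by $G$, contradicting Lemma~\ref{lem:noinv}. So $m\in\{0,1\}$, and the inverse transpose exchanges the two cases. For $m=1$, Lemma~\ref{lem:unique} shows that $E$ and $F$ are PVMs. Their stabilizers are given by Lemmas~\ref{lem:tame} and~\ref{lem:noinv}.
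\end{proof}

\emph{Until Subsection~\ref{sub:final} we assume that $\cC=\C p$, and we normalize $\Lambda$ as in Proposition~\ref{prop:boundary}.} For $x=ge_1\in\R^3\setminus\{0\}$, put $E_x=g\cdot E$. Then $E_x\ne E_{x'}$ when $x,x'$ are linearly independent. Since $E$ and $F$ are multiplicative, the convergence defining them is strong: for $\xi\in\cK$ and continuous $f$,
\begin{equation}\label{eq:strong}
\|m_{f(\pt)}(\xi w_{a^n})-(E(f)\xi)w_{a^n}\|_2\to0,\qquad
\|m_{f(\lin)}(\xi w_{b^n})-(F(f)\xi)w_{b^n}\|_2\to0 .
\end{equation}

\subsection{The link and the heights}
Inside the Hilbert ultrapower of $L^2(M)$, let $\cE$ be the closure of the sequences $(\xi_n)$ with $\sup_{n,\omega}\|\xi_n(\omega)\|_2<\infty$. Let $\cE_b\subset\cE$ be the closure of the sequences bounded in operator norm. The algebra $M$ acts on $\cE$ by left multiplication, and on the right by $\xi\cdot y=(\xi_n\alpha_{b^n}(y))$. These actions are normal on $\cE_b$, but need not be normal on $\cE$. Bounded sequences of multipliers also act on $\cE$.

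The action $\sigma$ is mixing by Howe--Moore. Hence
\[
V(y\otimes\ol{y'})=\big(y\,w_{b^n}\,\alpha_{b^n}(y')^*\big)_n\qquad(y,y'\in Mp)
\]
defines an $M$-bimodular isometry $V:\cK\otimes\ol\cK\to\cE_b$, which we call the \textbf{link}. For a PVM $\Psi$ on $\cK$, we write $\ol\Psi$ for the PVM $U\mapsto\ol{\Psi(U)}$ on $\ol\cK$. By \eqref{eq:strong} and \eqref{eq:comm},
\begin{equation}\label{eq:ends}
m_{f(\lin(s))}V=V(F(f)\otimes1),\qquad m_{f(\pt(s^{-1}))}V=V(1\otimes\ol E(f))
\end{equation}
for continuous $f$. The cocycle identity shows that if $g_nb^n=b^ng_n'$ with $g_n\to g$ and $g_n'\to g'$, then
\begin{equation}\label{eq:inv}
V(R_g\otimes\ol R_{g'})=(\alpha_{g_n})_n\,V .
\end{equation}
Let $\Sigma\cong\SL_2(\Z)\ltimes\Z^2$ be generated by $\Delta$ and $Q_u^-\cap\SL_3(\Z)$. For $g\in\Sigma$ put $g'=\lim b^{-n}gb^n$.

\begin{proposition}\label{prop:link}
Let $V':\cK\otimes\ol\cK\to\cE$ be an $\fA$-bimodular isometry such that $V'(R_g\otimes\ol R_{g'})=\alpha_gV'$ for all $g\in\Sigma$. Then $V'$ is a scalar multiple of $V$.
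\end{proposition}
\begin{proof}
Put $z=(z_n)=V'(p\otimes\ol p)$ and $\zeta=((z_nz_n^*)^{1/2})_n$. By the Powers--St\o rmer inequality, $\zeta\in\cE$. The main point is to show that $z\in\cE_b$.

Let $g\in\Sigma$ and $\eps>0$. By Kaplansky's theorem, choose unitaries $y,y'\in\fA$ that are $\eps$-close in $\|\cdot\|_2$ to $w_g+1-p$ and $w_{g'}+1-p$. The hypotheses give
\begin{equation}\label{eq:almost}
\|y\alpha_g(z)-z\cdot y'\|=\big\|yw_g^*\otimes\ol{w_{g'}^*}-p\otimes\ol{y'^*p}\big\|\le2\eps .
\end{equation}
By Powers--St\o rmer, $\|y\alpha_g(\zeta)y^*-\zeta\|\le2\sqrt\eps$, where the product with $y^*$ is the ordinary one. For $y_1\in\fA$ we have $\|y_1\zeta\|=\|y_1z\|=\|y_1p\|_2$. So $J(y_1p)=y_1\zeta$ defines a left $\fA$-modular isometry $J:\cK\to\cE$, and $\Phi'(f)=J^*m_fJ$ is a measurement. For contractions $y_1\in\fA$,
\[
\|JR_g(y_1p)-\alpha_g(J(y_1p))y^*\|\le\eps+2\sqrt\eps .
\]
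By \eqref{eq:comm}, right multiplication by $y^*$ almost commutes in norm with $m_f$ when $f$ is sufficiently invariant. Hence $\Phi'$ is $\Sigma$-tame.

By (E) and Lemma~\ref{lem:unique} with $\Phi=\Phi^+$, the point part of $\Phi'$ is a scalar multiple of $E$. It is fixed by $\Sigma\not\subset Q$, so it is zero. In other words, $\|m_{1_{\{\delta_1>r\}}}\zeta\|\to0$ as $r\to\infty$. Since $\zeta$ is self-adjoint, the same holds for $\delta_2$. So $\zeta$ is a limit of sequences that have a fixed finite Fourier support and bounded coefficients. Thus $\zeta\in\cE_b$, and $z\in\cE_b$ by polar decomposition.

The actions of $M$ on $\cE_b$ are normal. So $z=pz\cdot p$, and letting $\eps\to0$ in \eqref{eq:almost} gives $w_g\alpha_g(z)=z\cdot w_{g'}$. The vector $V(p\otimes\ol p)=(w_{b^n})$ satisfies the same relation. Hence $\xi_n=pz_nw_{b^n}^*\in L^2(pMp)$ satisfies $\|\sigma_g(\xi_n)-\xi_n\|_2\to0$ for all $g\in\Sigma$. The pair $(\Sigma,\Z^2)$ has relative property (T) \cite{BHV08}, and $L^2(pMp)\ominus\C p$ has no nonzero $\Z^2$-invariant vectors. Therefore $\|\xi_n-\tau(\xi_n)p\|_2\to0$. So $z$ is a multiple of $V(p\otimes\ol p)$, and the conclusion follows by bimodularity.
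\end{proof}

Let $\VV=(\R^3\setminus\{0\})/\{\pm1\}$ and $\VV^*=(\wedge^2\R^3\setminus\{0\})/\{\pm1\}$. These spaces fibre over $\PP$ and $\PP^*$. A matrix $S$ of rank two determines a pair $(w,q)\in\VV^*\times\VV$, unique up to $(w,q)\mapsto(rw,r^{-1}q)$, by
\begin{equation}\label{eq:wedge}
Sv\wedge Sv'=\pm\det(q,v,v')\,w\qquad(v,v'\in\R^3).
\end{equation}
Here $[w]$ is the image of $S$ and $[q]$ is its kernel. A subset of $\VV^*\times\VV$ is \textbf{saturated} if it is invariant under these rescalings.

\begin{proposition}\label{prop:heights}
There are numbers $\lambda_n>0$ and $c\in\R$, and covariant PVMs $\bF$ on $\VV^*$ and $\bE_x$ on $\VV$, lifting $F$ and $E_x$, with the following properties.
\begin{itemize}
\item[(i)] The formula $\Xi(\phi)=V^*(m_{\phi(s/\lambda_n)})_nV$, for $\phi\in C_c(M_3(\R))$, defines a POVM of total mass $1$ carried by the matrices of rank two.
\item[(ii)] For every saturated Borel set $\mathcal J$, the $\Xi$-measure of $\{S:(w,q)\in\mathcal J\}$ is $(\bF\otimes\ol\bE_{e_1})(\mathcal J)$. This projection commutes with $\Xi$.
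\item[(iii)] We have $g\cdot\bE_x=\bE_{gx}$, and $\bE_{rx}(f)=\bE_x(f(|r|^c\,\cdot))$ for $r\neq0$. The PVM $\bF$ is fixed by $Q_u^-$ and by the copy of $\SL_2(\R)$ acting on $\ell$.
\end{itemize}
\end{proposition}
\begin{proof}
Give $s\in\Lambda$ the probability $\|(w_{b^n})_s\|_2^2$, and let $\nu_n$ be the law of $\log\|{\wedge^2}s\|$. If $t_n\to0$, the multipliers by $\|{\wedge^2}s\|^{it_n}$ define a unitary of $\cE$ that commutes with $\alpha$ and with both actions of $\fA$. By Proposition~\ref{prop:link} it is a scalar on the range of $V$. So $|\widehat\nu_n(t_n)|\to1$ whenever $t_n\to0$. Apply the truncation inequality for characteristic functions to the symmetrization of $\nu_n$. It shows that the $\nu_n$, recentred at their medians $2\log\lambda_n$, are tight along the ultrafilter. Moreover $\delta_1$ is tight and $\delta_2\to\infty$ in probability, by Proposition~\ref{prop:boundary} and Lemma~\ref{lem:solid}. This proves (i) on the vector $p\otimes\ol p$, and then on its $\fA$-translates, which are total.

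Let $\chi_t$ be the unitary of $\cE$ given by the multipliers $(\|{\wedge^2}s\|/\lambda_n^2)^{it}$, and put $D_t=V^*\chi_tV$. By (i), $D_t$ is strongly continuous in $t$. Put $j_s([w])=|({\wedge^2}s)w|/|w|$. For fixed $s$, the ratio $\|{\wedge^2}(ss')\|/\|{\wedge^2}s'\|$ is asymptotic to $j_s(\lin(s'))$ as $\delta_2(s')\to\infty$. Together with \eqref{eq:ends} and \eqref{eq:inv}, this shows that every slice $h$ of $D_t$ in the first leg lies in $\cM$ and satisfies
\begin{equation}\label{eq:height}
[h,F]=0,\qquad u_s^*hu_s=hF(j_s^{it})\quad(s\in\Lambda),\qquad g\cdot h=h\quad(g\in Q_u^-).
\end{equation}
If $h,h'$ satisfy \eqref{eq:height}, then $h^*h'$ and $h'h^*$ are scalars by (E). So the solutions of \eqref{eq:height} are multiples of a single unitary. The same holds in the second leg, with $E$, $|sv|/|v|$ and $Q_u$ in place of $F$, $j_s$ and $Q_u^-$.

Thus, for small $t$, $D_t$ is a nonzero multiple of a unitary $D_t'$ which is an elementary tensor. The operators $\chi_t$ and $D'_t$ fail to be bimodular by the same factors. So $\chi_t^*VD_t'$ satisfies the hypotheses of Proposition~\ref{prop:link}. Hence $\chi_tV=VD_t$ for small $t$, and therefore for all $t$. So $(D_t)$ is a one-parameter unitary group of elementary tensors, and each factor can be chosen to be a one-parameter group. The joint spectral measure of $F$ and the first factor $(h_t)$ is a PVM $\bF$ on $\VV^*=\PP^*\times(0,\infty)$ with $h_t=\bF(|\cdot|^{it})$. It is covariant by \eqref{eq:height}. The second factor gives $\bE_{e_1}$ in the same way. Now (ii) follows from \eqref{eq:ends} and $\chi_tV=VD_t$.

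For $g\in Q^-$, the operator $g\cdot h_t$ again satisfies \eqref{eq:height}. So $g\cdot h_t=e^{it\beta(g)}h_t$ for a continuous homomorphism $\beta:Q^-\to\R$, which must vanish on $Q_u^-$ and $\SL_2(\R)$. Likewise $g\in Q$ rescales $\bE_{e_1}$ by $|g_{11}|^c$ for some $c\in\R$. So $\bE_{ge_1}=g\cdot\bE_{e_1}$ is well defined, and (iii) holds.
\end{proof}

\subsection{The speed is at most one}
We first show that the link carries $\bE_x$ from one leg to the other when $x\in\ell$.

Let $O\subset\PP$ be open. Let $W$ be a compact set of matrices of rank at least two, none of which kills a point of $\ol O$. For $f\in C_c^\infty(\VV)$, a Fourier series expansion gives
\begin{equation}\label{eq:expand}
f(Sv)=\sum_j\phi_j(S)\psi_j(v)\qquad(S\in W,\ [v]\in\ol O),
\end{equation}
where $\phi_j\in C(W)$, $\psi_j\in C_c(\VV)$ and $\sum_j\|\phi_j\|_\infty\|\psi_j\|_\infty<\infty$.

\begin{lemma}\label{lem:transfer}
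In Proposition~\ref{prop:heights} we may take $\lambda_n=2^{cn}$. Then, for $x\in\ell\setminus\{0\}$, every continuous $\phi$ supported in $W$ and every expansion \eqref{eq:expand},
\begin{equation}\label{eq:transfer}
\big(\bE_x(f)\otimes\ol E_x(O)\big)\,\Xi(\phi)=\sum_j\big(1\otimes\ol E_x(O)\ol\bE_x(\psi_j)\big)\,\Xi(\phi\phi_j).
\end{equation}
\end{lemma}
\begin{proof}
Fix contractions $y,y'\in Mp$. Put $Y_n=\alpha_{b^n}^{-1}(yw_{b^n})y'^*$ and $Y_n^\phi=m_{\phi(s/\lambda_n)}(Y_n)$, which is finitely supported. For $\eta,\zeta\in\cK$ let
\[
B_n^\phi(\eta,\zeta)=\langle Y_n^\phi\eta,R_{b^n}^*\zeta\rangle .
\]
If $\zeta\in Mp$, then $|B_n^\phi(\eta,\zeta)|\le\|\phi\|_\infty\|\eta\|_2\|\zeta\|_\infty$, and for every $\eta\in\cK$,
\begin{equation}\label{eq:Blim}
\lim_nB_n^\phi(\eta,\zeta)=\langle\Xi(\phi)(y\otimes\ol{y'}),\zeta\otimes\ol\eta\rangle .
\end{equation}
Indeed, this is the definition of $\Xi$ when $\eta\in Mp$, and it extends by the bound.

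Write $x=ge_1$. Call $\eta$ \emph{good} if $\eta=(g\cdot\Phi^+)(1_{T(\ol O,r)})\eta_0$ for some $r$ and $\eta_0\in\cK$. Good vectors lie in $E_x(\ol O)\cK$. If $\eta_0\in E_x(O)\cK$, they converge to $\eta_0$ as $r\to\infty$. We have $\lambda_n\to\infty$. So for large $n$ the adjoint of $Y_n^\phi$ is supported in $T(O',r')$, for a fixed $r'$ and a fixed closed set $O'$ disjoint from $\ol O$. By Lemma~\ref{lem:transverse}, $\|Y_n^\phi\eta\|_2$ stays bounded when $\eta$ is good. For good $\eta$, therefore, \eqref{eq:Blim} holds for \emph{every} $\zeta\in\cK$.

Put $r_n=2^{-cn}\lambda_n$. Since $b^nx=2^nx$, we have $R_{b^n}^*\bE_x(f)R_{b^n}=\bE_x(f(2^{-cn}\,\cdot))$. Move this operator past each $u_s$ in $Y_n^\phi$ by covariance, and use \eqref{eq:expand} with $S=s/\lambda_n$. For good $\eta$ and $\zeta\in Mp$, this gives
\[
B_n^\phi\big(\eta,\bE_x(f)^*\zeta\big)=\sum_jB_n^{\phi\phi_j}\big(\bE_x(\psi_j(r_n\,\cdot))\eta,\zeta\big).
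\]
We may pass to the limit on the left because $\eta$ is good, and on the right because $\zeta$ is bounded.

Suppose that $r_n$ tends to $0$ or $\infty$. Then the right side tends to $0$. So $(1\otimes\ol E_x(O))\Xi(\phi)=0$ for all $O$ and $\phi$ as above. By Proposition~\ref{prop:heights}(ii), $E_x(O)E_{e_1}(\PP\setminus\ol O)=0$ for all open $O$. This forces $E_x=E_{e_1}$, which is false. Hence $r_n$ has a finite positive limit. Replacing $\lambda_n$ by $2^{cn}$ only rescales $\Xi$ and $\bF$ by constants. Then $r_n=1$, and the limit of the last display is \eqref{eq:transfer}.
\end{proof}

If $f(Sv)=0$ for all $S\in W$ and all $v$ near a compact set $U$, then the $\psi_j$ can be chosen to vanish on $U$. Consequently, let $U,U'\subset\VV$ be compact, and let $S_0$ be a matrix of rank two with $\ker S_0\notin[U]$ and $S_0U\cap U'=\emptyset$. Then
\begin{equation}\label{eq:support}
\big(\bE_x(U')\otimes\ol\bE_x(U)\big)\,\Xi(W')=0
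\end{equation}
for all Borel subsets $W'$ of some neighbourhood of $S_0$.

\begin{proposition}\label{prop:area}
The PVM $\bF$ commutes with $\bE_x$ for every $x\in\ell\setminus\{0\}$. There is $\kappa>0$ such that, for linearly independent $x,x'\in\ell$ and Borel sets $U',Z',U''$,
\[
\bE_x(U')\,\bF(Z')\,\bE_{x'}(U'')=0
\]
unless $|v\wedge v'|=\kappa|x\wedge x'|^c|w|$ for some $(v,w,v')\in U'\times Z'\times U''$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $u$ be a unitary function of $F$. Then $u\otimes1$ commutes with the right side of \eqref{eq:transfer} and with $\Xi(\phi)$. Conjugate \eqref{eq:transfer} by $u\otimes1$, subtract, and let $\phi$ increase. We get
\[
\big(\bE_x(f)-u\bE_x(f)u^*\big)\otimes\ol{E_x(O)E_{e_1}(\PP\setminus\ol O)}=0 .
\]
The second factor is nonzero for some $O$. So $\bE_x$ commutes with $F$.

Applying the inverse transpose to both $\Gamma$ and $\Lambda$ exchanges points with lines and $a$ with $b$, and preserves all our assumptions. By the uniqueness in \eqref{eq:height}, it exchanges the two families of lifts up to constant factors. Hence $\bF$ also commutes with $E_x$. By covariance, the group commutator of $h_t=\bF(|\cdot|^{it})$ and $\bE_x(|\cdot|^{it'})$ now commutes with $\Lambda$. It is fixed by $Q_u^-$, so it is a scalar by (E). Therefore
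\begin{equation}\label{eq:weyl}
h_t\bE_x(U)h_t^*=\bE_x(e^{\beta t}U)
\end{equation}
for some $\beta\in\R$. The number $\beta$ does not depend on $x\in\ell\setminus\{0\}$, because $\SL_2(\R)$ fixes $h_t$.

\emph{Step 2.} Fix $x\in\ell\setminus\{0\}$. Since $E_x\ne E_{e_1}$, there are $f\in C_c(\VV)$ with $f\ge0$, and a closed set $O'\subset\PP$ disjoint from $[\operatorname{supp}f]$, such that $\bE_x(f)E_{e_1}(O')\bE_x(f)\ne0$. By strong continuity, we can fix $x'\in\ell$ close to $x$ and independent of it such that
\begin{equation}\label{eq:triple}
\bE_x(U)E_{e_1}(O')\bE_{x'}(U)\ne0,\qquad\text{where }U=\operatorname{supp}f .
\end{equation}
For compact sets $U_1,U_2\subset U$ and $U',U''\subset\VV$, put
\[
P_1=\bE_x(U')\otimes\ol\bE_x(U_1),\quad P_2=\bE_{x'}(U'')\otimes\ol\bE_{x'}(U_2),\quad\mathbf D=\bF\otimes\ol\bE_{e_1}.
\]
Let $\mathcal I$ be the saturated set of those $(w,q)$ with $[q]\in O'$ for which
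\[
|v\wedge v'|\ne|w|\,|\det(q,v_1,v_2)|\quad\text{for all }v\in U',\ v'\in U'',\ v_i\in U_i .
\]
If $S$ has $(w,q)\in\mathcal I$, then \eqref{eq:wedge} shows that $SU_1\cap U'=\emptyset$ or $SU_2\cap U''=\emptyset$. So \eqref{eq:support}, countable additivity and Proposition~\ref{prop:heights}(ii) give
\begin{equation}\label{eq:PDP}
P_1\mathbf D(\mathcal J)P_2=0\qquad\text{for every saturated Borel set }\mathcal J\subset\mathcal I .
\end{equation}

\emph{Step 3.} Suppose that $\beta\ne0$. Take $U_1=U_2=U$, and take $U',U''$ with disjoint images in $\PP$. Let $\mathcal J$ be a saturated Borel set on which $[q]\in O'$ and $|w||q|$ is bounded. After multiplying $U'$ and $U''$ by a large common factor, we have $\mathcal J\subset\mathcal I$. By \eqref{eq:weyl}, this rescaling is a conjugation by some $h_t\otimes1$, which commutes with $\mathbf D$. So $P_1\mathbf D(\mathcal J)P_2=0$ for the original sets as well. Letting $\mathcal J$ increase and using \eqref{eq:triple}, we get $\bE_x(U')\bE_{x'}(U'')=0$. Then $E_x=E_{x'}$, a contradiction. Hence $\beta=0$, which is the first assertion.

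\emph{Step 4.} Now $\bF\otimes1$ commutes with $P_1$. So \eqref{eq:PDP} also holds for the sets $\mathcal J\cap(Z'\times\VV)$. These form a $\pi$-system generating the Borel subsets of $\mathcal I$. Hence \eqref{eq:PDP} holds for every Borel set $\mathcal J\subset\mathcal I$.

By \eqref{eq:triple} and repeated subdivision, there is a point $(v_1,q,v_2)$ with the following property. Each of its neighbourhoods contains a compact product $U_1\times Z\times U_2$ with $U_i\subset U$, $[Z]\subset O'$ and
\[
T=\bE_x(U_1)\bE_{e_1}(Z)\bE_{x'}(U_2)\ne0 .
\]
Put $\kappa_0=|\det(q,v_1,v_2)|$. Suppose that $U',Z',U''$ are compact and contain no solution of $|v\wedge v'|=\kappa_0|w|$. Then $Z'\times Z\subset\mathcal I$ once the neighbourhood is small enough. So $\bE_x(U')\bF(Z')\bE_{x'}(U'')\otimes\ol T=0$, and the first factor vanishes. This extends to Borel sets by regularity. We have $\kappa_0>0$ because $E_x\ne E_{x'}$. Every independent pair in $\ell$ is obtained from $(x,x')$ by rescaling $x$ and applying an element of $\SL_2(\R)$. So Proposition~\ref{prop:heights}(iii) gives the general case.
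\end{proof}

\begin{proposition}\label{prop:speed}
We have $c\le1$.
\end{proposition}
\begin{proof}
Suppose that $c>1$, and put $x_t=e_3+te_2$ for $t\in[0,1]$. The projections
\[
\bE_{e_2}(\{|v|\le K\})\,\bF(\{K^{-1}\le|w|\le K\})
\]
increase to $1$ as $K\to\infty$. Let $\eta$ be a unit vector in the range of one of them. Since $|x_t\wedge e_2|=1$ and $|v\wedge v'|\le|v||v'|$, Proposition~\ref{prop:area} gives
\[
\bE_{x_t}(\{|v|<\kappa K^{-2}\})\,\eta=0\qquad\text{for all }t .
\]
Give $\PP$ the distance $|v\wedge v'|/(|v||v'|)$. Fix $t\ne t'$, and put $E'=E_{x_t}$, $E''=E_{x_{t'}}$ and $\rho=\kappa^{-1}K^5|t-t'|^c$. Apply Proposition~\ref{prop:area} again, using that $\bF$ commutes with both lifts. It gives
\[
\langle E'(O)\eta,E''(O')\eta\rangle=0\qquad\text{whenever }\operatorname{dist}(O,O')>\rho .
\]

Let $f$ be a real $1$-Lipschitz function on $\PP$. Partition $\PP$ into Borel cells $O_i$ of diameter at most $\rho$, so that each cell is within distance $\rho$ of at most $C$ cells, with $C$ an absolute constant. Let $f_i$ be $f$ minus its value at a point of $O_i$. Put $\eta_i'=E'(O_i)\eta$ and $\eta_j''=E''(O_j)\eta$. Then $\|(E'(f)-E''(f))\eta\|^2$ is the real part of
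\[
\sum_{i,j}\Big(\langle E'(f_i^2)\eta_i',\eta_j''\rangle-2\langle E'(f_i)\eta_i',E''(f_i)\eta_j''\rangle+\langle\eta_i',E''(f_i^2)\eta_j''\rangle\Big),
\]
because each summand is unchanged when a constant is added to $f_i$. Only pairs of cells within distance $\rho$ contribute, and each contributes at most $16\rho^2\|\eta_i'\|\|\eta_j''\|$. Hence
\[
\|(E_{x_t}(f)-E_{x_{t'}}(f))\eta\|\le C_K|t-t'|^c .
\]
Since $c>1$, the function $t\mapsto E_{x_t}(f)\eta$ is constant. Such vectors $\eta$ are total, so $E_{x_0}=E_{x_1}$. This is a contradiction.
\end{proof}

\subsection{Proof of the main theorems}\label{sub:final}
\begin{proof}[Proof of Theorem~\ref{thm:index}]
By Proposition~\ref{prop:boundary}, $\cC$ is atomic. After cutting by a minimal projection we may assume $\cC=\C p$.

Let $B(r)=\{g\in G:\|g\|\le r\}$. In Cartan coordinates, Haar measure has density $\prod_{i<j}\sinh\log(\mu_i/\mu_j)$. It follows that $\operatorname{vol}B(r)\le Cr^6$. It also follows that $\operatorname{vol}(\Omega b^n\Omega)\ge C^{-1}2^{6n}$, where $\Omega=B(2)$.

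By Proposition~\ref{prop:heights}(i), Lemma~\ref{lem:transfer} and Proposition~\ref{prop:speed}, there are infinitely many $n$ for which $w_{b^n}$ is within $\frac1{10}$ of a vector supported in $B(C2^n)$. Approximate the $w_g$, $g\in\Omega$, by finitely many finitely supported contractions, and use the cocycle identity. After enlarging $C$, we find that $w_g$ has at least half of its squared norm on $B(C2^n)$, for these $n$ and all $g\in\Omega b^n\Omega$. By \eqref{eq:unfold},
\begin{equation}\label{eq:count}
\sum_{s\in\Lambda\cap B(C2^n)}\psi(s)\ge C^{-1}2^{6n},\qquad\text{where }\psi(s)=\sum_{\gamma\in\Gamma}\|\theta(\gamma)_s\|_2^2 .
\end{equation}

Let $P=\theta(L(\Gamma))$. Let $\mathcal N$ be the commutant of the right action of $P$ on $L^2(M_0)p$, with its canonical trace $\Tr$. Let $e\in\mathcal N$ be the projection onto $L^2(P)$, so that $\Tr(eyey^*)=\sum_\gamma|\langle y,\theta(\gamma)\rangle|^2$ for $y\in M_0$. Using the matrix units of $M_k(\C)$, put $\tilde e=\sum_je_{1j}\,e\,e_{j1}$. Then $\psi(s)$ is a constant multiple of $\Tr(\tilde e\,u_s\tilde eu_s^*)$. So $\psi\ge0$ is a matrix coefficient of the conjugation representation of $\Lambda$ on $L^2(\mathcal N,\Tr)$.

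Induce this representation to $G$. Choose a bounded open neighbourhood $O$ of the identity with $O^{-1}O\cap\Lambda=\{1\}$. Let $\xi$ be the induced vector that equals $\tilde e$ on $O$ and vanishes off $O\Lambda$. Up to a constant factor,
\[
\langle g\xi,\xi\rangle=\sum_{s\in\Lambda}\psi(s)\operatorname{vol}(O\cap gOs^{-1}).
\]
The $s$-th term is supported in $OsO^{-1}$ and has integral $\operatorname{vol}(O)^2\psi(s)$. By \eqref{eq:count}, the averages of $\langle g\xi,\xi\rangle$ over the balls $B(r)$ do not tend to $0$. By Howe--Moore, the induced representation has a nonzero invariant vector. This means that $\Lambda$ is a lattice, and that some nonzero $T\in L^2(\mathcal N,\Tr)$ commutes with all $u_s$. Averaging $T^*T$ over $\mathrm U(k)$ gives a nonzero positive element of finite trace that commutes with $M_0$. Since $M_0'\cap\mathcal N\cong\cC^{\mathrm{op}}=\C$, we obtain $\Tr(1)<\infty$. So $P\subset pM_0p$ has finite index.
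\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:index}, $\Lambda$ is a lattice, hence ICC. Each minimal projection $q\in\cC$ gives an irreducible $L(\Gamma)$--$L(\Lambda)$ correspondence $q(\C^k\otimes\ell^2(\Lambda))$ of finite dimension on both sides. We use the main theorem of \cite{OAI26}, with trivial cocycles: \emph{if $\Gamma$ is a lattice in $\SL_3(\R)$ and $\Lambda$ is a countable ICC group, then every $L(\Gamma)$--$L(\Lambda)$ correspondence of finite dimension on both sides is a summand of a finite direct sum of models.} A model is the representation of $\Gamma\times\Lambda$ induced from a finite dimensional unitary representation of the graph $H$ of an isomorphism between finite index subgroups. Thus each model is the correspondence of a standard embedding.

Since $\Gamma$ and $\Lambda$ are ICC, the commensurator $H'$ of $H$ in $\Gamma\times\Lambda$ meets both factors trivially. So $H'$ is again such a graph, it contains $H$ with finite index, and it is its own commensurator. By induction in stages and Mackey's irreducibility criterion (see \cite{Co75}), every model is a finite direct sum of irreducible models. Hence the embedding $\theta(\cdot)q$ is standard. In particular $(\Tr\otimes\tau_\Lambda)(q)$ is a positive integer. So $p$ is a sum of finitely many minimal projections of $\cC$, and the theorem follows.
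\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Every extremal character of $\Gamma$ is either regular or finite dimensional \cite{Pe14,BH21}. By property (T), $\Gamma$ has only countably many finite dimensional irreducible representations. So if $\pi$ is not a direct sum of finite dimensional representations, there is a nonzero central projection $p\in\pi(\Gamma)''$ such that $\pi(\cdot)p$ extends to an embedding of $L(\Gamma)$. By Theorem~\ref{thm:main}, $\tau_\Lambda(p)$ is an integer. So $p=1$, and the embedding is standard with $A=\Gamma$ and $d=1$. This is the stated formula.

A unital endomorphism of $L(\Gamma)$ preserves the trace, so it is normal and is of this form. By Margulis' superrigidity theorem \cite{Ma91}, $\iota$ extends to an automorphism of $G$. Such automorphisms preserve Haar measure. So $\iota(\Gamma)$ has the same covolume as $\Gamma$, and $\iota$ is onto.
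\end{proof}

\begin{example}
The group $\Gamma=\SL_3(\Z)$ is perfect, and its only nontrivial outer automorphism is the inverse transpose. So every unital endomorphism of $L(\SL_3(\Z))$ is either inner or the inverse transpose composed with an inner automorphism. If $\Lambda<\Gamma$ is a proper subgroup, then $L(\Gamma)$ does not embed unitally in $L(\Lambda)$. It embeds in a matrix algebra over $L(\Lambda)$ exactly when $[\Gamma:\Lambda]<\infty$. If $\Lambda$ is a cocompact lattice in $\SL_3(\R)$, then $\Gamma$ and $\Lambda$ are not abstractly commensurable. Hence neither of $L(\Gamma)$ and $L(\Lambda)$ embeds in an amplification of the other.
\end{example}

\end{document}
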